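\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\code}{\mathcal{C}}
\newcommand{\da}{\mathsf{a}}
\newcommand{\db}{\mathsf{b}}
\newcommand{\dc}{\mathsf{c}}
\newcommand{\de}{\mathsf{e}}
\newcommand{\dw}{\mathsf{w}}
\newcommand{\DE}{\mathsf{T}}
\newcommand{\vn}{\circledast}
\newcommand{\cn}{\boxast}

\begin{document}
\title{\sc The Maxwell Construction and Decay of Correlations for Regular LDPC Codes at All Noise Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study optimal (MAP) decoding of regular low-density parity-check codes on an arbitrary binary-input memoryless symmetric channel. Consider any ensemble with variable degree at least three and rate at most one half, for example the $(3,6)$ ensemble. We prove that its MAP threshold is the area threshold. Below the threshold the MAP bit error rate vanishes. Above it, in the limit of large block length, the belief propagation estimate of a bit approaches the MAP estimate exponentially fast in the number of iterations. At every noise level other than the threshold, the average correlation between two code bits decays exponentially with their distance. This proves the Maxwell conjecture for these ensembles; it was known on the erasure channel and for sufficiently large degrees. We also show that the conjecture is false for regular ensembles in general. For large variable degree $\ell$, the boundary between its validity on all channels and its failure lies at check degree $r$ with $\log_2 r\sim 4\ell/\ln\ell$.
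\end{abstract}

\section{\sc Introduction}\label{section-1}

The belief propagation (BP) decoder of a low-density parity-check (LDPC) code is local, and its performance is computed by density evolution (DE). The optimal, or MAP, decoder uses the whole graph. A central prediction of the theory is that the two are nevertheless tied by a Maxwell construction \cite{RU}, \cite{MMU}, \cite{MMRU}. For a regular ensemble, one integrates the performance curve of BP (the BP-GEXIT curve) downwards from the useless channel until the area equals the rate. The noise level reached in this way is the area threshold. The prediction is that it is the MAP threshold, and that above it the BP and MAP curves coincide.

On the binary erasure channel (BEC) this is a theorem \cite{MMU}. On general channels, physical degradation, correlation inequalities and interpolation give one-sided bounds \cite{MMRU}, \cite{Macris}, \cite{Montanari}. Kudekar and Macris \cite{KM} approached the converse through the correlations of the MAP decoder. Using cluster expansions, they proved exponential decay of correlations for LDPC codes at low enough noise, and deduced that DE computes the MAP curve there. They left open the high noise side for codes without variable nodes of degree one. For a regular ensemble this is the side on which the MAP curve is not zero.

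Giurgiu, Macris and Urbanke \cite{GMU} later established the Maxwell construction, and the equality of the two curves almost everywhere above the threshold, for even check degree and sufficiently large degrees. Their proof passes through spatially coupled codes and the threshold saturation theorem of \cite{KRU}. To our knowledge, the question has remained open for the small degrees used in practice, including the $(3,6)$ ensemble on the binary symmetric channel (BSC) and on the Gaussian channel. Decay of correlations down to the threshold has also remained open.

The main obstacle is not the variational formula of the replica method, for which there are now general techniques \cite{ASS}, \cite{CKPZ}, \cite{CP}. That formula maximizes the Bethe entropy over fixed points of DE, which are probability distributions. One has to show that a nontrivial maximizer is the particular fixed point that BP reaches.

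In this work we do so for all regular ensembles with variable degree at least three and rate at most $\frac12$, and for many others, on all symmetric channels at once. The argument compares each moment of a fixed point with the scalar recursion of the BEC. It is quantitative, and it gives exponential decay of correlations at every noise level except the threshold. We also show that some restriction on the degrees is necessary. At very high rates, on a channel with both errors and erasures, the MAP threshold is strictly below the area threshold. For large degrees the positive and negative results meet, up to a factor $1+o(1)$ in the logarithm of the check degree.

Section \ref{section-2} gives the model, the results and the strategy. Section \ref{section-3} identifies the maximizer of the Bethe entropy, and section \ref{section-4} draws the consequences for the decoders. Section \ref{section-5} treats the range of degrees and the counterexample. The appendices contain a cavity bound, an elementary lemma, and the additional argument needed for the $(3,5)$ and $(3,6)$ ensembles.

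\section{\sc Models and Main Results}\label{section-2}

Let $3\le \ell<r$. A code $\code$ of the $(\ell,r)$-regular ensemble has $n$ variable nodes with $\ell$ sockets each and $n\ell/r$ check nodes with $r$ ports each. Sockets and ports are matched uniformly at random. The design rate is $R=1-\ell/r$. Bits take values $\pm1$ and are sent over a binary-input memoryless symmetric (BMS) channel with half-loglikelihoods $l_i$. The MAP decoder uses the measure
\[
\frac1Z\prod_{c}\frac12\Bigl(1+\prod_{i\in\partial c}x_i\Bigr)\prod_{i=1}^n e^{l_ix_i},
\]
whose average is written $\langle-\rangle$. The BP estimate after $d$ iterations is $\langle x_i\rangle^{BP}_d$. We write $\bE_\code$ for the average over codes, $\bE_{l^n}$ for the average over the noise, and $\bE$ for both. Entropies are in bits, $h_2$ is the binary entropy function, and $h_n=\frac1n\bE_\code H(X^n\mid Y^n)$.

We identify a BMS channel $\da$ with the law of $s=(\tanh l)^2\in[0,1]$, and write $a_k=\int s^k\,\da(ds)$ for its moments. The useless channel $\Delta_0$ has $s=0$ and the perfect channel $\Delta_\infty$ has $s=1$. Put
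\[
\gamma_k=\frac1{2k(2k-1)\ln2},\qquad
\eta(s)=h_2\Bigl(\frac{1-\sqrt s}2\Bigr)=\sum_{k\ge1}\gamma_k(1-s^k),
\]
and note that $\sum_k\gamma_k=1$. The entropy of $\da$ is $H(\da)=\sum_k\gamma_k(1-a_k)$. The variable and check node operations $\vn$ and $\cn$ satisfy
\begin{equation}\label{rules}
(\da\cn\db)_k=a_kb_k,\qquad H(\da\vn\db)=\sum_k\gamma_k(1-a_k)(1-b_k).
\end{equation}
We write $\da'\succeq\da$ if $\da'$ is degraded with respect to $\da$. This order is preserved by both operations and implies $a'_k\le a_k$ for all $k$. The set of channels is weakly compact, and $H,\vn,\cn$ are continuous. These standard facts are in \cite[Chapter 4]{RU} and \cite[Section II]{KYMP}.

The transmission channel is denoted by $\dc$. To a variable-to-check density $\da$ we always associate the check-to-variable and extrinsic densities
\[
\db=\da^{\cn(r-1)},\qquad \de=\db^{\vn\ell},
\]
and any decoration of $\da$ is inherited by $\db$ and $\de$. Density evolution is the map $\DE\da=\dc\vn\db^{\vn(\ell-1)}$. The iterates $\da^{(d)}=\DE^d\Delta_0$ improve monotonically and converge to a fixed point $\da^{BP}$, which is monotone in $\dc$. Every fixed point $\da$ satisfies $\da^{(d)}\succeq\da$ for all $d$. The Bethe entropy is
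\begin{equation}\label{bethe}
\Phi(\da;\dc)=H(\dc\vn\de)-\ell H(\db)+\frac{\ell(r-1)}{r}H(\da^{\cn r}).
\end{equation}
We set $A(\dc)=\Phi(\da^{BP};\dc)$. A channel is said to be \emph{above threshold} if $A(\dc)>0$, \emph{at threshold} if $A(\dc)=0$ and $\da^{BP}\neq\Delta_\infty$, and \emph{below threshold} otherwise. These notions involve DE only.

Two explicit functions describe the ensembles that we treat:
\begin{align}
\phi(m)&=R-m+\pi(m),\qquad \pi(m)=(\ell-1)m^{r-1}(1-m)+\tfrac{\ell}{r}m^r,\label{phi}\\
F(v)&=\sum_k\gamma_k\phi(v^k)=\eta(v)-(\ell-1)\eta(v^{r-1})+\bigl(\ell-1-\tfrac\ell r\bigr)\eta(v^r).\label{F}
\end{align}

\noindent{\bf Class of ensembles.} {\it The class $\mathcal E$ consists of the pairs $(3,5)$ and $(3,6)$, and of all pairs $3\le\ell<r$ such that:
\begin{enumerate}
\item[(E1)] $\ln r<(\ell-1)(r-1)\ln\frac r{r-1}$;
\item[(E2)] there is $v\in(0,1)$ with $\phi'(v)\le0$ and $F(v)<0$.
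\end{enumerate}}

For instance $(6,32)$ satisfies both conditions, with $v=0.915$. Theorem \ref{theorem-3} below shows that $\mathcal E$ contains every pair of rate at most $\frac12$. From now on $K=(\ell r)^2$, and $C,\kappa,\xi$ are positive constants that depend only on $\ell,r,\dc$ and may change from line to line.

\begin{theorem}[BP is optimal above the MAP threshold]\label{theorem-1}
Let $(\ell,r)\in\mathcal E$ and let $\dc$ be any BMS channel.
\begin{enumerate}
\item[(a)] We have $\vert h_n-\max\{0,A(\dc)\}\vert\le Cn^{-\kappa}$.
\item[(b)] If $\dc$ is below threshold, then $\bE[1-\langle x_i\rangle^2]\le Cn^{-\kappa}$.
\item[(c)] If $\dc$ is above threshold, then for all $d$ and $n$
\[
\bE\bigl[(\langle x_i\rangle-\langle x_i\rangle_d^{BP})^2\bigr]\le C\bigl(e^{-d/\xi}+n^{-\kappa}+K^d/n\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Decay of correlations at all noise levels]\label{theorem-2}
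Let $(\ell,r)\in\mathcal E$ and let $\dc\ne\Delta_0$ be any BMS channel that is not at threshold. For all $n$ and all $1\le d\le\ln n$,
\[
\bE_\code\Bigl[\max_{j:\ {\rm dist}(i,j)\ge d}\bE_{l^n}\vert\langle x_ix_j\rangle-\langle x_i\rangle\langle x_j\rangle\vert\Bigr]\le Ce^{-d/\xi}.
\]
\end{theorem}

The left side decreases with $d$. The bound therefore extends to $d\le L\ln n$ for any fixed $L\geq 1$, with $\xi$ replaced by $L\xi$, which covers the scale of the diameter of the graph. Unlike the low noise bound of \cite{KM}, it is an average over the ensemble.

Consider now a continuous family of channels $\dc_\epsilon$, $0\le\epsilon\le\epsilon_{\max}$, that runs from $\Delta_\infty$ to $\Delta_0$ and is strictly ordered by degradation. We call it smooth if the moments are continuously differentiable on $(0,\epsilon_{\max})$, with derivatives $\dot c_k$ that are locally bounded uniformly in $k$. The BEC, the BSC and the Gaussian channel are smooth families. The MAP and BP GEXIT functions are
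\[
g_n(\epsilon)=\frac{dh_n}{d\epsilon},\qquad g^{BP}(\epsilon)=-\sum_k\gamma_k\dot c_k\,(1-e_k^{BP}).
\]
The second one is the limit of the GEXIT function of the BP decoder as first $n\to\infty$ and then $d\to\infty$.

\begin{corollary}[Maxwell construction]\label{corollary-1}
Let $(\ell,r)\in\mathcal E$. In every such family there is $\epsilon_*$ such that $\dc_\epsilon$ is below threshold for $\epsilon<\epsilon_*$ and above threshold for $\epsilon>\epsilon_*$. In particular $\epsilon_*$ is the MAP threshold. If the family is smooth, then
\[
\lim_{n\to\infty}g_n(\epsilon)=\begin{cases}0,&0<\epsilon<\epsilon_*,\\ g^{BP}(\epsilon),&\epsilon_*<\epsilon<\epsilon_{\max},\end{cases}
\qquad\text{and}\qquad\int_{\epsilon_*}^{\epsilon_{\max}}g^{BP}(\epsilon)\,d\epsilon=R.
\]
\end{corollary}

Our last result says how far these statements extend.

\begin{theorem}[Range of validity]\label{theorem-3}
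For every $\delta>0$ there is $\ell_0(\delta)$ such that the following hold.
\begin{enumerate}
\item[(a)] The class $\mathcal E$ contains all pairs with $3\le\ell<r\le2\ell$. It also contains all pairs $\ell<r$ with $\ell\ge\ell_0(\delta)$ and $\log_2r\le(4-\delta)\ell/\ln\ell$.
\item[(b)] Suppose that $\ell\ge\ell_0(\delta)$ and $\log_2r\ge(4+\delta)\ell/\ln\ell$, or that $\ell\ge3$ is fixed and $r$ is large enough. Then there is $p\in(0,\frac12)$ with the following property. On the BSC$(p)$ followed by erasures with probability $\epsilon\in[0,1]$, we have $\liminf_nh_n>0$ for every $\epsilon$, and yet $\int_0^1g^{BP}d\epsilon>R$. Moreover $\liminf_ng_n(\epsilon)<g^{BP}(\epsilon)$ on a set of positive measure.
\end{enumerate}
\end{theorem}

If the family in (b) is preceded by the BSCs with crossover probability between $0$ and $p$, its MAP threshold is strictly below its area threshold, and BP is suboptimal at noise levels above both the BP and MAP thresholds.

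We close this section with the strategy. At a fixed point the Bethe entropy equals $\sum_k\gamma_k\phi(a_k)$, where $\phi$ is the Bethe entropy along the fixed points of the BEC. This is the moment expansion of an expression used in \cite{KRU}; see also \cite{Bocz} for bounds obtained from such expansions. The function $\phi$ decreases up to a point $m_*$, which corresponds to the BP threshold of the BEC. We show that a nontrivial fixed point with nonnegative Bethe entropy has all its moments below $m_*$. On that range degradation increases $\sum_k\gamma_k\phi(a_k)$, so the most degraded fixed point, which is $\da^{BP}$, is the maximizer. The same comparison gives exponential convergence of DE. A cavity bound with a polynomial error then transfers these facts to the finite code.

\section{\sc The Maximizer of the Bethe Entropy}\label{section-3}

Let $\Phi^*(\dc)=\max_\da\Phi(\da;\dc)$. The maximum exists by compactness, and $\Phi^*\ge\Phi(\Delta_\infty;\dc)=0$. Define
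\[
\Psi(\da)=\sum_k\gamma_k\phi(a_k).
\]
From \eqref{rules} and \eqref{bethe} we get, for every density $\da$,
\begin{equation}\label{identity}
\Phi(\da;\dc)=\Psi(\da)-\bigl[H(\da\vn\db)-H(\DE\da\vn\db)\bigr].
\end{equation}
In particular $\Phi=\Psi$ at fixed points. Next,
\begin{equation}\label{phiprime}
\phi'(m)=(\ell-1)(r-1)m^{r-2}(1-m)-(1-m^{r-1}).
\end{equation}
For $0<m<1$ this has the sign of $(\ell-1)(r-1)-\sum_{j=0}^{r-2}m^{-j}$. Hence there is $m_*\in(0,1)$ such that $\phi'<0$ on $[0,m_*)$ and $\phi'>0$ on $(m_*,1)$. Also $\phi(0)=R$, $\phi(1)=0$, and $\pi'=1+\phi'\ge0$.

\subsection{Locating the maximizers}

The first lemma is known \cite{KYMP}. We include the short proof.

\begin{lemma}\label{lemma-fp}
Every maximizer of $\Phi(\cdot\,;\dc)$ is a fixed point of $\DE$.
\end{lemma}

\begin{proof}
Suppose $\DE\da\ne\da$ and put $\da_t=(1-t)\da+t\DE\da$. By \eqref{rules},
\[
\frac d{dt}\Phi(\da_t;\dc)=\ell(r-1)\sum_k\gamma_k\,a_{t,k}^{r-2}\bigl((\DE\da)_k-a_k\bigr)\bigl((\DE\da_t)_k-a_{t,k}\bigr).
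\]
If $\da\ne\Delta_0$, all $a_k$ are positive and the derivative is positive at $t=0$. If $\da=\Delta_0$, then $\DE\da=\dc\neq\Delta_0$ and $(\DE\da_t)_k\ge c_k>tc_k=a_{t,k}$, so the derivative is positive for $0<t<1$. In both cases $\da$ is not a maximizer.
\end{proof}

\begin{lemma}\label{lemma-F}
Assume (E1). If $F(v_0)<0$ for some $v_0\in(0,1)$, then $F<0$ on $[v_0,1)$.
\end{lemma}

This is a statement about one explicit function, and is proved in appendix \ref{app-B}. It applies to all densities because the BSC is the worst case.

\begin{lemma}\label{lemma-bsc}
Assume (E1) and $F(v_0)<0$ with $v_0\in(0,1)$. If $\da\ne\Delta_\infty$ and $a_j\ge\max\{m_*,v_0^j\}$ for some integer $j\ge1$, then $\Psi(\da)<0$.
\end{lemma}

\begin{proof}
If $a_k>m_*$ for all $k$, every $\phi(a_k)$ is negative. Otherwise there is a real $\nu\ge j$ with $a_\nu=m_*$. Let $v=m_*^{1/\nu}$. Since $a_k^{1/k}$ is nondecreasing in $k$, we have $v_0\le v<1$ and
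\[
m_*\le a_k\le v^k\quad(k\le\nu),\qquad v^k\le a_k\le m_*\quad(k\ge\nu).
\]
In both cases $a_k$ lies between $v^k$ and the minimum point of $\phi$, so $\phi(a_k)\le\phi(v^k)$. Therefore $\Psi(\da)\le F(v)<0$ by lemma \ref{lemma-F}.
\end{proof}

\begin{proposition}\label{prop-key}
Let $(\ell,r)\in\mathcal E$. For any channel, every fixed point $\da\ne\Delta_\infty$ with $\Psi(\da)\ge0$ satisfies $a_1<m_*$.
\end{proposition}

\begin{proof}
Under (E1) and (E2), apply lemma \ref{lemma-bsc} with $j=1$ and the point $v_0\le m_*$ given by (E2). For $(3,5)$ and $(3,6)$ the fixed point equation has to be used as well; this is done in appendix \ref{app-C}.
\end{proof}

\subsection{The maximizer is the BP fixed point}

\begin{proposition}\label{prop-bp}
Let $(\ell,r)\in\mathcal E$ and let $\da\ne\Delta_\infty$ maximize $\Phi(\cdot\,;\dc)$. Then $a_1<m_*$ and $\da=\da^{BP}$. Moreover, with $\theta=\min_{0\le m\le a_1}(-\phi'(m))\in(0,1]$,
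\begin{equation}\label{rate}
0\le H(\da^{(d)})-H(\da)\le(1-\theta)^d.
\end{equation}
\end{proposition}

\begin{proof}
By lemma \ref{lemma-fp}, $\da$ is a fixed point with $\Psi(\da)=\Phi^*\ge0$, so $a_1<m_*$. We have $a_k^{(d)}\le a_k\le a_1$ for every $k$. Thus
\[
\Psi(\da^{(d)})-\Psi(\da)\ge\theta\sum_k\gamma_k(a_k-a_k^{(d)})=\theta\bigl[H(\da^{(d)})-H(\da)\bigr].
\]
On the other hand $\Phi(\da^{(d)};\dc)\le\Phi^*=\Psi(\da)$. By \eqref{identity} and \eqref{rules},
\[
\Psi(\da^{(d)})-\Psi(\da)\le\sum_k\gamma_k(a_k^{(d+1)}-a_k^{(d)})(1-b_k^{(d)})\le H(\da^{(d)})-H(\da^{(d+1)}).
\]
Together these give $H(\da^{(d+1)})-H(\da)\le(1-\theta)[H(\da^{(d)})-H(\da)]$, which is \eqref{rate}. Hence $a_k^{(d)}\to a_k$ for every $k$, and $\da=\da^{BP}$.
\end{proof}

Since $\Phi^*\ge\max\{0,A\}$, proposition \ref{prop-bp} shows that
\begin{equation}\label{star}
\Phi^*(\dc)=\max\{0,A(\dc)\}.
\end{equation}
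It also shows that $\dc$ is below threshold exactly when $\Delta_\infty$ is the only maximizer. We record two more consequences of \eqref{rules}. First, $\Phi$ is affine in the channel:
\begin{equation}\label{affine}
\Phi(\da;\dc')-\Phi(\da;\dc)=\sum_k\gamma_k(c_k-c'_k)(1-e_k).
\end{equation}
So if $\dc$ is at or above threshold, every strictly degraded channel is above threshold. Second, changing one factor at a time gives, for $\da'\succeq\da$,
\begin{equation}\label{lipschitz}
\sum_k\gamma_k(e_k-e'_k)=H(\de')-H(\de)\le\ell(r-1)\bigl[H(\da')-H(\da)\bigr].
\end{equation}

\section{\sc The MAP Decoder and its Correlations}\label{section-4}

We take $X^n$ uniform on $\{-1,+1\}^n$ and give the receiver the values of all parity checks together with $Y^n$. By channel symmetry, this standard coset formulation changes none of the quantities in theorems \ref{theorem-1} and \ref{theorem-2}.

For a fixed code, let $\hat\de$ be the channel from $X_i$ to all observations except $Y_i$. The entropy of $X_i$ given all observations is $H(\dc\vn\hat\de)$. Along a smooth path of channels, the chain rule and \eqref{rules} give the GEXIT formula \cite{MMRU}
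\begin{equation}\label{gexit}
\frac{dh_n}{d\epsilon}=-\sum_k\gamma_k\dot c_k\,\bE_\code[1-\hat e_k].
\end{equation}
Let $N_d(i)$ be the ball of radius $2d$ around $i$, and $\langle x_i\rangle_{N_d}$ the posterior mean given the outputs and checks in this ball. The ball is a tree except with probability $O(K^d/n)$. When it is a tree, $\langle x_i\rangle_{N_d}=\langle x_i\rangle_d^{BP}$ and $\de^{(d)}\succeq\hat\de$. Therefore
\begin{equation}\label{degrade}
\bE_\code[\hat e_k]\ge e_k^{(d)}-CK^d/n\qquad\text{for all }k.
\end{equation}
The following bound is proved in appendix \ref{app-A}.

\begin{lemma}[Cavity bound]\label{lemma-cavity}
For all $3\le\ell<r$ and every BMS channel, $h_n\le\Phi^*(\dc)+C_0n^{-1/9}$, where $C_0$ depends only on $\ell$ and $r$.
\end{lemma}

We will degrade the channel by erasures, and improve it by revealing bits:
\[
\dc_\tau=(1-\tau)\dc+\tau\Delta_0,\qquad \dc^\tau=(1-\tau)\dc+\tau\Delta_\infty.
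\]

\begin{proof}[Proof of theorem \ref{theorem-1}(a)]
By \eqref{star} and lemma \ref{lemma-cavity}, only the lower bound for $\dc$ above threshold remains. All $\dc_\tau$ are then above threshold. Their BP fixed points $\da_\tau$ are degraded with respect to that of $\dc$, so \eqref{rate} holds for all of them with the same $\theta$.

The function $f(\tau)=\Phi^*(\dc_\tau)$ is a maximum of affine functions with slopes in $[0,1]$. It is Lipschitz, and wherever it is differentiable \eqref{affine} gives $f'(\tau)=\sum_k\gamma_kc_k(1-e_{\tau,k})$. By \eqref{gexit}, \eqref{degrade}, \eqref{lipschitz} and \eqref{rate},
\[
\frac d{d\tau}h_n(\dc_\tau)\le f'(\tau)+\ell(r-1)(1-\theta)^d+CK^d/n.
\]
Take $d=\lfloor\ln n/(2\ln K)\rfloor$ and integrate over $[0,1]$. Since $h_n(\Delta_0)\ge R=f(1)$, we obtain $h_n(\dc)\ge f(0)-Cn^{-\kappa}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem-1}(b)]
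There is $\tau>0$ with $\Phi^*(\dc_\tau)=0$. Otherwise, for all small $\tau>0$, the channel $\dc_\tau$ has a maximizer with first moment below $m_*$. A limit point of these as $\tau\to0$ is a maximizer for $\dc$ different from $\Delta_\infty$, which is impossible below threshold.

The extrinsic channel is degraded as $\tau$ grows. So \eqref{gexit} and lemma \ref{lemma-cavity} give
\begin{equation}\label{below}
\tau\gamma_1c_1\,\bE_\code[1-\hat e_1]\le h_n(\dc_\tau)-h_n(\dc)\le C_0n^{-1/9},
\end{equation}
where $\hat\de$ refers to $\dc$. Here $c_1>0$, because $\Delta_0$ is above threshold. Finally $\bE_{l^n}[1-\langle x_i\rangle^2]\le1-\hat e_1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem-1}(c)]
Write $\da=\da^{BP}$ and $\tau_0=\Phi^*(\dc)/2$. By \eqref{affine}, $\Phi^*(\dc^\tau)\ge\Phi^*(\dc)-\tau$. So for $\tau\le\tau_0$ the channel $\dc^\tau$ is above threshold, and its maximizer is its BP fixed point $\da^\tau$. We have $\da\succeq\da^\tau\succeq\da^{\tau_0}$, and all the moments involved are at most $a_1^{\tau_0}<m_*$. Consequently, for some $\theta_0>0$,
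\[
\tau\ge\Psi(\da)-\Psi(\da^\tau)\ge\theta_0\bigl[H(\da)-H(\da^\tau)\bigr].
\]
Using $\da^\tau$ as a trial density for $\dc$, and then \eqref{lipschitz}, we find
\[
\Phi^*(\dc)-\Phi^*(\dc^\tau)\ge\tau H(\dc\vn\de^\tau)\ge\tau H(\dc\vn\de)-C\tau^2.
\]
The extrinsic channel improves along the path $\dc^\tau$, so \eqref{gexit} gives
\[
h_n(\dc)-h_n(\dc^\tau)\le\tau\,\bE_\code H(\dc\vn\hat\de).
\]
Now use part (a) for $\dc$ and lemma \ref{lemma-cavity} for $\dc^\tau$. This yields $\bE_\code H(\dc\vn\hat\de)\ge H(\dc\vn\de)-C\tau-Cn^{-\kappa}/\tau$. With $\tau=\min\{\tau_0,n^{-\kappa/2}\}$ and a new $\kappa$,
\begin{equation}\label{bit}
\bE_\code H(\dc\vn\hat\de)\ge H(\dc\vn\de)-Cn^{-\kappa}.
\end{equation}

The average entropy of $X_i$ given the observations in $N_d(i)$ is at most $H(\dc\vn\de^{(d)})+CK^d/n$. Its excess over the left side of \eqref{bit} is a conditional mutual information. By Pinsker's inequality, \eqref{lipschitz} and \eqref{rate},
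\begin{equation}\label{local}
\bE\bigl[(\langle x_i\rangle-\langle x_i\rangle_{N_d})^2\bigr]\le C\bigl((1-\theta)^d+n^{-\kappa}+K^d/n\bigr).
\end{equation}
Replacing $\langle x_i\rangle_{N_d}$ by $\langle x_i\rangle_d^{BP}$ costs another $O(K^d/n)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem-2}]
Below threshold the covariance is at most $(1-\langle x_i\rangle^2)^{1/2}$ in absolute value, for every $j$. The claim follows from theorem \ref{theorem-1}(b), since $n^{-\kappa}\le e^{-\kappa d}$.

Above threshold, fix the code and a node $j\notin N_{d'}(i)$. Let $\langle-\rangle_0$ be the posterior without $Y_j$, and put
\[
\Gamma=\langle x_ix_j\rangle_0-\langle x_i\rangle_0\langle x_j\rangle_0,\qquad m=\langle x_j\rangle_0,\qquad t=\tanh l_j.
\]
Reweighting by $1+tx_j$ gives
\[
\langle x_i\rangle-\langle x_i\rangle_0=\frac{t\,\Gamma}{1+tm},\qquad
\langle x_ix_j\rangle-\langle x_i\rangle\langle x_j\rangle=\frac{(1-t^2)\Gamma}{(1+tm)^2}.
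\]
If $\vert m\vert=1$ both left sides vanish. The variable $\vert t\vert$ is independent of the other observations. Given both, the sign of $t$ is $\pm$ with probability $(1\pm\vert t\vert m)/2$, so the conditional mean of $(1+tm)^{-2}$ is $(1-t^2m^2)^{-1}$. It follows that
\[
\bE_{l^n}\vert\langle x_ix_j\rangle-\langle x_i\rangle\langle x_j\rangle\vert\le\bE_{l^n}\vert\Gamma\vert,\qquad
c_1\bE_{l^n}[\Gamma^2]\le\bE_{l^n}\bigl[(\langle x_i\rangle-\langle x_i\rangle_0)^2\bigr].
\]
Now $\langle x_i\rangle_0$ is the best mean square approximation of $\langle x_i\rangle$ that does not use $Y_j$, and $\langle x_i\rangle_{N_{d'}}$ does not use $Y_j$. Hence
\[
\max_{j\notin N_{d'}(i)}\bE_{l^n}\vert\langle x_ix_j\rangle-\langle x_i\rangle\langle x_j\rangle\vert
\le\Bigl(c_1^{-1}\bE_{l^n}\bigl[(\langle x_i\rangle-\langle x_i\rangle_{N_{d'}})^2\bigr]\Bigr)^{1/2}.
\]
Take $d'=\lfloor(d-1)/(2\ln K)\rfloor$, so that $2d'<d$ and $K^{d'}\le\sqrt n$. Averaging over the code and using \eqref{local} completes the proof.
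\end{proof}

\begin{proof}[Proof of corollary \ref{corollary-1}]
The function $\Phi^*(\dc_\epsilon)$ is continuous and nondecreasing, from $0$ to $R$. So the channels above threshold form an interval $(\epsilon_*,\epsilon_{\max}]$. By the remark after \eqref{affine}, no $\epsilon<\epsilon_*$ is at threshold.

For $\epsilon<\epsilon_*$, \eqref{below} gives $\bE_\code[\hat e_k]\to1$ for every $k$. For $\epsilon>\epsilon_*$, \eqref{degrade} gives $\liminf_n\bE_\code[\hat e_k]\ge e_k^{BP}$, while \eqref{bit} reads
\[
\sum_k\gamma_k(1-c_k)\bigl(\bE_\code[\hat e_k]-e_k^{BP}\bigr)\le Cn^{-\kappa}.
\]
As $c_k<1$, we get $\bE_\code[\hat e_k]\to e_k^{BP}$ for every $k$. Dominated convergence in \eqref{gexit} gives the limit of $g_n$. Integrating over compact subintervals of $(\epsilon_*,\epsilon_{\max})$ and using theorem \ref{theorem-1}(a) gives the area identity.
\end{proof}

\section{\sc Low Rate versus High Rate}\label{section-5}

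\begin{proof}[Proof of theorem \ref{theorem-3}(a)]
The right side of (E1) is at least $(\ell-1)(1-1/r)$. This proves (E1) for $\ell\ge4$ and $r\le2\ell$, and in the asymptotic range. For $\ell=3$ and $r=4,5,6$ it follows by direct evaluation, the closest case being $\ln6<1.80<1.82<10\ln1.2$.

We turn to (E2). Since $\pi$ is increasing,
\begin{equation}\label{Fbound}
F(v)\le\eta(v)-\ell/r+\pi(v).
\end{equation}
For $r\le2\ell$ put $\sigma=\ell/r\in[\frac12,1)$ and $v=1-0.6\sigma\le0.7$. For the five remaining pairs with $\ell\le4$, the exact formulas \eqref{F} and \eqref{phiprime} give
\[
\begin{array}{c|ccccc}
(\ell,r)&(3,4)&(4,5)&(4,6)&(4,7)&(4,8)\\\hline
\phi'(v)&-0.017&-0.117&-0.145&-0.163&-0.176\\
F(v)&-0.031&-0.118&-0.067&-0.036&-0.016
\end{array}
\]
Let $\ell\ge5$. From $-\ln(1-w)\ge w/(1-w/2)$ we get
\[
-(r-2)\ln v\ge\frac{0.6(\ell-2\sigma)}{1-0.3\sigma}\ge0.7\ell-0.93.
\]
The middle expression is monotone in $\sigma$, so the last step needs checking only at $\sigma=\frac12$ and $\sigma=1$. Therefore
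\begin{align*}
\phi'(v)+1&\le\bigl(0.6\ell(\ell-1)+0.7\bigr)e^{0.93-0.7\ell}\le0.98,\\
\pi(v)/\sigma&\le\bigl(0.42(\ell-1)+0.49\bigr)e^{0.93-0.7\ell}\le0.17,
\end{align*}
both bounds being largest at $\ell=5$. By concavity $\eta(v)\le2\sigma\eta(0.7)\le0.82\sigma$. So $F(v)<0$ by \eqref{Fbound}.

Finally let $r>2\ell$ and $\log_2r\le(4-\delta)\ell/\ln\ell$, with $\ell\to\infty$. Take $v=1-t/r$ with $t=(1+\delta/4)\ln\ell$. Then $\ell(t+1)v^{r-2}\to0$, so $\phi'(v)\to-1$ and $r\pi(v)\to0$. From $h_2(p)\le p\log_2(e/p)$,
\[
r\eta(v)\le(1+o(1))\tfrac t4\log_2r\le(1+o(1))\bigl(1-\tfrac{\delta^2}{16}\bigr)\ell.
\]
Again $F(v)<0$ by \eqref{Fbound}.
\end{proof}

The counterexample has a simple mechanism. A few errors make the conditional entropy positive, while most parity checks remain reliable. These checks allow the MAP decoder to fill in erasures that stop BP.

\begin{proof}[Proof of theorem \ref{theorem-3}(b)]
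Let $p_r=\frac12(1-(1-2p)^r)$. We first show that the conclusion holds whenever
\begin{equation}\label{counter}
\frac\ell r\,h_2(p_r)<h_2(p)<-\phi(m_*).
\end{equation}
At $\epsilon=0$ the conditional entropy is the entropy of the error pattern minus that of its syndrome. Each syndrome bit has entropy at most $h_2(p_r)$. This is Gallager's bound \cite{Gallager}, and it gives $h_n\ge h_2(p)-\frac\ell rh_2(p_r)>0$. Erasures only increase $h_n$.

For $0\le m\le m_*$ put $\epsilon(m)=(1-m)/(1-m^{r-1})^{\ell-1}$. The erasure density with all moments equal to $m$ is a fixed point for the BEC$(\epsilon(m))$. Our channel is degraded with respect to this BEC, so $1-e_k^{BP}\ge(1-m^{r-1})^\ell$. Since $\dot c_k=-(1-2p)^{2k}$,
\[
g^{BP}(\epsilon(m))\ge(1-h_2(p))(1-m^{r-1})^\ell.
\]
By \eqref{phiprime}, $\epsilon'(m)(1-m^{r-1})^\ell=\phi'(m)$. As $R-\phi(m_*)\le1$, we obtain
\[
\int_0^1g^{BP}d\epsilon\ge(1-h_2(p))\bigl(R-\phi(m_*)\bigr)\ge R-\phi(m_*)-h_2(p)>R.
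\]
On the other hand $\int_0^1g_n\,d\epsilon\le h_n(\Delta_0)$. This is the average rate, which tends to $R$ for regular ensembles \cite[Lemma 3.27]{RU}. Fatou's lemma gives the last assertion of (b).

It remains to satisfy \eqref{counter}. Let $\ell\ge3$ be fixed and $r\to\infty$. Then
\[
-r\phi(m_*)\ge-r\phi(1-1/r)\to\ell-1-(2\ell-1)/e>0.15.
\]
Choose $p$ with $rh_2(p)=0.1$. Then $rp\to0$, so $h_2(p_r)\to0$ and \eqref{counter} holds for large $r$.

Now let $\ell\to\infty$ with $\log_2r\ge(4+\delta)\ell/\ln\ell$. Evaluating $\phi$ at $1-2(\ln\ell)/r$ gives $-r\phi(m_*)\ge\ell-3\ln\ell$. Choose $p$ with $rh_2(p)=\ell-4\ln\ell$. Then $p\le\ell/r$, and
\[
rp\le\frac{\ell}{\log_2(1/p)}\le\frac{\ln\ell}{4+\delta/2}.
\]
Hence $1-h_2(p_r)\ge\gamma_1(1-2p)^{2r}\ge\ell^{-1+\delta'}$ for some $\delta'>0$ depending on $\delta$. Thus $\ell h_2(p_r)\le\ell-\ell^{\delta'}<rh_2(p)$ for large $\ell$.
\end{proof}

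\section{\sc Conclusion}

For regular ensembles of rate at most $\frac12$, and for high rates when the variable degree is large enough, DE determines the MAP decoder on every symmetric channel away from the threshold, and correlations decay exponentially on both sides of it. Regularity alone does not guarantee the Maxwell picture.

Several questions remain. For small $\ell$ there is a wide gap between the two parts of theorem \ref{theorem-3}; for example we do not decide the case $(3,7)$. Our counterexample mixes errors and erasures, and it is possible that the Maxwell construction holds for all degrees on the BSC and on the Gaussian channel. For irregular variable degrees the channel no longer drops out of the Bethe entropy at a fixed point, so another argument is needed. Finally, we have not addressed BP run for many more than $\ln n$ iterations.

\appendix

\section{\sc The Cavity Bound}\label{app-A}

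We prove lemma \ref{lemma-cavity}. The method is the scheme of Aizenman, Sims and Starr \cite{ASS}, combined with the decorrelation obtained by revealing a few bits \cite{Mon08}, \cite{CKPZ}, and a reservoir of free sockets as in \cite{CP}. We give the details because we need a polynomial error. Implied constants depend only on $\ell,r$, and $n$ may be assumed large.

Let $G(N,M,T)$ be the random graph with $N$ variables, $M$ checks and $T$ pins. A pin has one port and reveals the variable attached to it. The ports are mapped to the $N\ell$ sockets by a uniform injection. Let $\mathcal H(N,M,T)$ be the average entropy of the uniform vector $X^N$ given the graph, the channel outputs, and the values of the checks and pins. Removing one check or pin increases the entropy of any such system by an amount in $[0,1]$.

Set $q=\lceil n^{1/2}\rceil$, $T_0=\lceil n^{1/4}\rceil$ and $M_N=N\ell/r-q$, for $N\equiv n\pmod r$. Let $\bar{\mathcal H}(N)$ be the average of $\mathcal H(N,M_N,T)$ over $0\le T<T_0$. Then $nh_n\le\bar{\mathcal H}(n)+T_0$ and $\bar{\mathcal H}(N)\le N$. Since $\Phi^*\ge0$, it suffices to prove
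\begin{equation}\label{increment}
\bar{\mathcal H}(N+r)-\bar{\mathcal H}(N)\le r\Phi^*(\dc)+O(n^{-1/9}),\qquad n^{3/4}\le N\le n.
\end{equation}

\emph{Decorrelation.} Put $J=r\ell(r-1)$. The graph $G_0=G(N,M_N-\ell(r-1),0)$ has $rq+J$ free sockets. List them in a uniformly random order $\omega$, and let $Z_1,Z_2,\dots$ be the bits of their variables. Let $\mathcal O_T$ consist of $G_0$, its observations, and the first $T$ sockets with their bits. The numbers $u_T=H(Z_{T+1}\mid\mathcal O_T,\omega)$ lie in $[0,1]$. By exchangeability $H(Z_{T+j}\mid\mathcal O_T,\omega)=u_T$ for all $j\ge1$.

By the chain rule, the expected relative entropy between the posterior law of $Z_{T+1},\dots,Z_{T+J}$ and the product of its marginals is $\sum_{j<J}(u_T-u_{T+j})$. Its average over $T<T_0$ telescopes and is at most $J^2/T_0$. By Pinsker's inequality, the total variation distance $D$ between these two laws has mean $O(n^{-1/8})$.

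\emph{Two completions.} Pin the first $T$ sockets and use the next $J$ in two ways. In the first, attach $\ell(r-1)$ new checks to them. The result has the law of $G(N,M_N,T)$.

In the second, add $r$ new variables and $r\ell$ new checks. Each new check uses one new socket and $r-1$ of the $J$ old ones. Up to labels, the result is $G(N+r,M_{N+r},T)$ conditioned on the event that the $r\ell$ new sockets are matched to distinct checks. This event has probability $1-O(q/N)$.

The conditioning changes the average entropy by $O(q/N)=O(n^{-1/4})$. Indeed, extend the injection to a bijection by adding dummy ports. Any two assignments of the new sockets are related by a permutation that moves at most $2r\ell$ ports. This permutation maps one conditional law to the other, and changes the entropy by at most $2r\ell$.

\emph{The increment.} In each completion the entropy equals $H(X^N\mid\mathcal O_T)$, plus the entropy of the new variables given their outputs, minus the conditional entropy of the new check values. The last term is determined by the posterior law of $Z_{T+1},\dots,Z_{T+J}$. By continuity of the entropy on a finite alphabet, replacing this law by the product of its marginals costs $O(D^{8/9})$, which is $O(n^{-1/9})$ on average. Sampling the $J$ sockets with replacement costs a further $O(1/q)$.

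Let $\da$ be the empirical law of the squared posterior mean, given $\mathcal O_T$, over the unpinned free sockets. After these replacements the $J$ bits are independent, with squared means drawn independently from $\da$. The first completion changes the entropy by $-\ell(r-1)H(\da^{\cn r})$.

In the second, consider one new variable and the $\ell$ parities of old bits that it meets. Before the new checks are observed their joint entropy is $H(\dc)+\ell H(\db)$, and afterwards it is $H(\dc\vn\de)$. So the check values have entropy $H(\dc)+\ell H(\db)-H(\dc\vn\de)$, and the second completion changes the entropy by $r[H(\dc\vn\de)-\ell H(\db)]$. The difference between the two completions is $r\Phi(\da;\dc)\le r\Phi^*(\dc)$. This proves \eqref{increment}.\qed

\section{\sc The Sign of $F$}\label{app-B}

We prove lemma \ref{lemma-F}. For $t>0$ let
\[
g(t)=\eta(e^{-t}),\qquad N(t)=-tg''(t),\qquad M(t)=\frac{g(t)}t-g'(t)=\frac1t\int_0^tN.
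\]
Both $N$ and $M$ are positive and tend to $\gamma_1/2$ as $t\to0$. For a positive function $f$ write $\varepsilon_f=tf'/f$. We say that $f$ has property (P) if $\min\{\varepsilon_f,0\}$ is nonincreasing.

\emph{The function $N$ has (P).} We have $N=\frac12\gamma_1t(S_1+S_2)$, where $S_1=\sum_{k\ge1}e^{-kt}$ and $S_2=\sum_{k\ge1}e^{-kt}/(2k-1)$. From $S_1'=-S_1/(1-e^{-t})$ and $S_2'=-(S_1+S_2)/2$,
\[
1-\varepsilon_N=\frac t2+\frac ED,\qquad E=\frac t{1-e^{-t}},\qquad D=1+\frac{S_2}{S_1}=2-\sum_{j\ge1}\frac{2e^{-jt}}{4j^2-1}.
\]
Here $E$ is convex, $D$ is increasing and concave, and $E(0)=D(0)=1$. For $\lambda\ge1$ the function $E-(\lambda-t/2)D$ is therefore convex on $[0,2\lambda]$ and nonpositive at $0$. So $\{1-\varepsilon_N\le\lambda\}$ is an interval starting at $0$, which is (P).

\emph{The function $M$ has (P).} Integration by parts gives $\varepsilon_M(t)=\int_0^t\varepsilon_NN\big/\int_0^tN$. If this average is negative, then by (P) the minimum of $\varepsilon_N$ on $(0,t]$ is attained at $t$. Hence $\varepsilon_M'(t)\le0$. In particular $M$ first increases and then decreases.

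\emph{At most one change of sign.} Put $\Lambda=(\ell-1)(r-1)-1$ and $u=(r-1)s$. Since $(g/t)'=-M/t$, formula \eqref{F} becomes
\[
J(s):=\frac{F(e^{-s})}s=\int_s^{u}M\,\frac{dt}t-\Lambda\int_u^{rs}M\,\frac{dt}t.
\]
Condition (E1) says that $\zeta=\frac12\gamma_1\bigl(\Lambda\ln\frac r{r-1}-\ln(r-1)\bigr)$ is positive. We claim that $J'(s)\ge0$ whenever $-\zeta<J(s)<0$.

If $\varepsilon_M(u)<0$, then (P) gives
\[
sJ'(s)=\int_s^u\varepsilon_MM\frac{dt}t-\Lambda\int_u^{rs}\varepsilon_MM\frac{dt}t\ge\varepsilon_M(u)J(s)>0.
\]
If $\varepsilon_M(u)\ge0$, then $M$ is nondecreasing on $(0,u]$. In this case $M(rs)\ge M(u)$ would imply $M\ge M(u)$ on $[u,rs]$, and hence $J(s)\le-\zeta$. So $M(rs)<M(u)$, and
\[
sJ'(s)=M(u)-M(s)+\Lambda\bigl(M(u)-M(rs)\bigr)>0.
\]
By the claim, $J$ cannot pass from a nonnegative value to a negative one as $s$ increases. This is the lemma.\qed

\section{\sc The $(3,5)$ and $(3,6)$ Ensembles}\label{app-C}

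We prove proposition \ref{prop-key} for $\ell=3$ and $r=5,6$, where (E1) holds. The idea is that $\Psi(\da)\ge0$ and $a_1\ge m_*$ force $\da$ to have a large entropy for its first moment, and that the output of a variable node cannot have such a large entropy. All numbers below are rounded values of the explicit functions shown.

We use constants $m_0$ and $\rho$, and put
\begin{align*}
\lambda_j&=\sum_k\gamma_k\rho^{j(k-1)}=\rho^{-j}\bigl(1-\eta(\rho^j)\bigr),\\
P(m)&=\sum_k\gamma_k\pi(m\rho^{k-1})=2\lambda_{r-1}m^{r-1}-(2-\tfrac3r)\lambda_rm^r,\\
Q(m)&=\sum_k\gamma_k\phi(m\rho^{k-1})=R-\lambda_1m+P(m).
\end{align*}
The values are
\[
\begin{array}{c|ccccccc}
r&m_0&\rho&\lambda_1&\lambda_{r-1}&\lambda_r&Q(m_0)&Q(\rho)\\\hline
5&0.67&0.7&0.845662&0.753406&0.743049&-0.0034&-0.0050\\
6&0.7394&0.83&0.888601&0.778273&0.766931&-0.0010&-0.0005
\end{array}
\]
In both cases $\phi'(m_0)<0$, so $m_*>m_0>\rho^2$. The functions $\phi$ and $\pi$ are convex on $[0,\frac67]$. Hence $Q$ is convex and negative on $[m_0,\rho]$. Note that $F(\rho)=Q(\rho)<0$.

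Suppose that $\da\ne\Delta_\infty$ is a fixed point with $\Psi(\da)\ge0$ and $a_1\ge m_*$. Lemma \ref{lemma-bsc}, with $v_0=\rho$ and $j=1,2$, gives $a_1\in[m_0,\rho]$ and $a_2<m_*$.

\subsection{A lower bound on the entropy}

Let $\mu_k=a_1\rho^{k-1}$. The sequence $a_k/\mu_k$ is log-convex and starts at $1$. So $a_k\le\mu_k$ for $k\le k_0$ and $a_k>\mu_k$ for $k>k_0$, for some $1\le k_0\le\infty$. Put $m=a_{k_0+1}$, or $m=0$ if $k_0=\infty$. Then $m<m_*$, and each $a_k$ satisfies either $m\le a_k\le\mu_k$ or $\mu_k<a_k\le m$. Therefore every differentiable convex function $f$ on $[0,\rho]$ obeys
\begin{equation}\label{major}
\sum_k\gamma_kf(a_k)\le\sum_k\gamma_kf(\mu_k)+f'(m)\Sigma,\qquad \Sigma=\sum_k\gamma_k(a_k-\mu_k).
\end{equation}
With $f=\phi$ we get $0\le Q(a_1)+\phi'(m)\Sigma$, which forces $\Sigma<0$. The last term in \eqref{major} may thus be dropped when $f$ is also increasing. Taking $f=\pi$ and $f(x)=x^{r-1}$, and using $\Psi(\da)=H(\da)-\frac3r+\sum_k\gamma_k\pi(a_k)$, we find
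\begin{equation}\label{lower}
H(\da)\ge\tfrac3r-P(a_1),\qquad\sum_{k\ge2}\gamma_kb_k\le(\lambda_{r-1}-\gamma_1)b_1\le(\gamma_1-0.6644)\,b_1.
\end{equation}

\subsection{An upper bound on the entropy}

The fixed point equation gives $\da=\dw\vn\db$ with $\dw=\dc\vn\db$. For two BSCs with parameters $s$ and $y$, one minus the first moment of their $\vn$ product is
\[
\frac{(1-s)(1-y)}{1-sy}=(1-s)-(1-s)^2\sum_{k\ge1}s^{k-1}y^k.
\]
Together with \eqref{rules}, this gives for any $\beta$
\begin{equation}\label{spread}
H(\da)-\beta(1-a_1)=\int\Bigl\{\eta(s)-\beta(1-s)-\sum_{k\ge1}b_kG_k(s)\Bigr\}\,\dw(ds),
\end{equation}
where $G_k(s)=\gamma_k(1-s^k)-\beta(1-s)^2s^{k-1}$.

Let $0\le\beta\le1.1$. We claim that
\begin{equation}\label{abel}
-\sum_{k\ge2}b_kG_k(s)\le(1-s)\sum_{k\ge2}\gamma_kb_k.
\end{equation}
Since $b_k$ is nonincreasing, summation by parts reduces this to the nonnegativity of all the partial sums $\sum_{k=2}^j(G_k(s)+\gamma_k(1-s))$. After division by $1-s$, it suffices to show that
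\[
L_j(s):=\sum_{k=2}^j\gamma_k(2+s+\dots+s^{k-1})\ge1.1\,(s-s^j),\qquad j\ge2,\quad 0\le s\le1.
\]
The polynomials $L_j(s)+1.1s^j-1.1s$ are convex on $[0,1]$. Their approximate minimum points, and lower bounds for their minima, are
\[
\begin{array}{c|ccccccccccc}
j&2&3&4&5&6&7&8&9&10&11&12\\\hline
s&.45&.52&.57&.60&.63&.65&.67&.68&.70&.71&.72\\
\min&.022&.019&.016&.015&.015&.017&.019&.022&.026&.030&.034
\end{array}
\]
The convex polynomial $L_{13}(s)-1.1s$ has minimum greater than $0.003$, near $s=0.84$. This covers all $j\ge13$ and proves \eqref{abel}.

Put $t=1-s$. The function $\eta(1-t)$ has positive third derivative. It therefore lies below the quadratic that touches it at $t=0.2775$ and meets it at $t=1$. The data at the point of tangency are $h_2(0.075)=0.384312$ and slope $1.066027$, and they give
\[
\eta(1-t)\le0.06571+1.2303\,t-0.296\,t^2,\qquad0\le t\le1.
\]
Insert this, \eqref{abel} and the second bound of \eqref{lower} in \eqref{spread}. We obtain $H(\da)-\beta(1-a_1)\le U$, where
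\[
U=\max_{0\le t\le1}\bigl\{0.06571+(1.2303-\beta-0.6644\,b_1)\,t-(0.296-\beta b_1)\,t^2\bigr\}.
\]

\subsection{Comparison of the two bounds}

The first bound of \eqref{lower} says that
\[
H(\da)-\beta(1-a_1)\ge V:=\tfrac3r-P(a_1)-\beta(1-a_1).
\]
Regard $U$ and $V$ as functions of $b_1=a_1^{r-1}\le0.4$. The function $U$ is convex. The second derivative of $V$ has the sign of $(2r-3)\lambda_rb_1-\beta(r-2)$, so $V$ is concave for $\beta\ge1.05$. It is thus enough to check $U<V$ at the ends of intervals that cover $[m_0,\rho]$:
\[
\begin{array}{ccc|cc|cc}
&&&\multicolumn{2}{c|}{\text{left end}}&\multicolumn{2}{c}{\text{right end}}\\
r&\beta&\text{range of }a_1&U&V&U&V\\\hline
5&1.05&[0.67,\,0.7]&0.07209&0.09031&0.06817&0.09805\\
6&1.05&[0.7394,\,0.8]&0.07009&0.07036&0.07636&0.08152\\
6&1.1&[0.8,\,0.83]&0.06571&0.07152&0.07159&0.07598
\end{array}
\]
In every case $U<V$. This contradiction proves proposition \ref{prop-key}.\qed

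\end{document}
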